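\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\begin{center}
{\LARGE Absolutely Continuous Spectrum on Tree-like Graphs\\[4pt] for Arbitrary Single-Site Distributions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

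\begin{abstract}
We prove purely absolutely continuous spectrum for the weakly disordered Anderson model on regular trees with subdivided edges, up to a sharp energy threshold that reaches beyond the spectrum of the Laplacian. No moment and no regularity is required of the potential. In particular, on the Bethe lattice the whole spectrum is absolutely continuous for every small bounded i.i.d.\ potential, Bernoulli potentials included.
\end{abstract}

\section{Introduction}

The Anderson model describes an electron hopping on a graph whose sites carry independent random energies. Eigenvalues correspond to trapped electrons and absolutely continuous spectrum corresponds to transport. One would like to know at which energies transport survives weak disorder, and whether the answer depends on the fine properties of the random energies.

On $\mathbb{Z}^d$, $d\ge3$, absolutely continuous spectrum has only recently been announced, for the uniform distribution~\cite{O}. More is known on the Bethe lattice of degree $K+1$, where the adjacency operator has spectrum $[-2\sqrt K,2\sqrt K]$. Klein~\cite{K} proved that the spectrum stays purely absolutely continuous on compact subsets of the interior of this interval. Other approaches to this range are in~\cite{ASW,FHS,AB,JLW,JL}; all of them assume some moment. Aizenman and Warzel~\cite{AW} discovered that resonances create absolutely continuous spectrum up to the energies $\pm(K+1)$, beyond which localization sets in~\cite{A}. Drogin and Smart~\cite{DS} then proved purity on compact subsets of $(-K-1,K+1)$ for potentials with a finite fourth moment and a regular density. Both~\cite{AW} and~\cite{DS} need a density, so they say nothing about Bernoulli potentials.

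For trees that are not regular, the weak disorder results we know of stay inside the unperturbed spectrum. Keller, Lenz and Warzel~\cite{KLW} treated bounded potentials on a class of trees of finite cone type in which all vertices branch. Halasan~\cite{H} treated the binary tree whose two forward edges carry $m$ and $n$ extra vertices. She assumed $m\ne n$ and a moment of order greater than $2$, and removed a finite set of energies.

Here we remove these three restrictions and extend her theorem to the full range of resonant delocalization, for every single-site distribution. The Bethe lattice is a special case, and there the result removes the moment and density hypotheses from the delocalization theorem of~\cite{DS}.

\subsection*{Statement of the Main Result}

\begin{defn}
Fix integers $K\ge2$ and $m_1,\dots,m_K\ge0$. Take the rooted tree, with origin $o$, in which every vertex has $K$ forward edges numbered $1,\dots,K$. Call its vertices \emph{principal}, and insert $m_i$ \emph{auxiliary} vertices in each edge numbered $i$. The resulting tree is $\T$. The \emph{children} $x_1,\dots,x_K$ of a principal vertex $x$ are the principal vertices at the far ends of its forward edges.
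\end{defn}

On $\ell^2(\T)$ we consider $H=\Delta+V$, where:
\begin{enumerate}
\item $(\Delta\varphi)(x)=\sum_{y\sim x}(\varphi(x)-\varphi(y))$.
\item $V$ is multiplication by independent real random variables $V(x)$ with common law $\nu$. We call $\nu$ \emph{$\epsilon$-weak} if $\nu([-\epsilon,\epsilon])\ge1-\epsilon$.
\end{enumerate}

Let $\HH$ be the upper half plane and let $G_0(x,y;\lambda)$, $\lambda\in\HH$, be the kernel of $(\Delta-\lambda)^{-1}$. The ratio
$$a_i(\lambda)=|G_0(o,x_i;\lambda)/G_0(o,x;\lambda)|$$
does not depend on the principal vertex $x$. Let $D$ be the finite set of numbers $2-2\cos\frac{\pi j}{m_i+1}$, $1\le j\le m_i$, $1\le i\le K$. The functions $a_i$ and $1/G_0(o,o;\cdot)$ extend continuously to $\R\setminus D$, and we define the open sets
$$F=\{\lambda\in\R\setminus D: G_0(o,o;\lambda)\in\HH\},\qquad F_1=\{\lambda\in\R\setminus D: a_1(\lambda)+\dots+a_K(\lambda)>1\}.$$
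The set $F$ is the spectrum of $\Delta$ up to finitely many points, and $F_1\supset\overline F\setminus D$. These facts are proved in Section~\ref{free}.

\begin{thm}\label{main}
For every compact $J\subset F_1$ there is $\epsilon>0$ with the following property. If $\nu$ is any $\epsilon$-weak law, then with probability one the set $J\cap(F+\supp\nu)$ is contained in the spectrum of $H$, and the spectrum there is purely absolutely continuous.
\end{thm}

\noindent{\it Remarks.}

\noindent 1). For any real random variable $q$, the law of $kq$ is $\epsilon$-weak once $|k|$ is small. A compact $E\subset F$ lies in $F+\supp\nu$ once $\epsilon$ is small. So Theorem~\ref{main} contains the main theorem of~\cite{H}, with no moment, no exceptional set, and $m=n$ allowed.

\noindent 2). Apart from finitely many points, $F_1$ cannot be enlarged; see Proposition~\ref{sharp}.

\noindent 3). The proof is unchanged if the origin has an extra forward edge. With all $m_i=0$ this gives the Bethe lattice, where $F=\{|\lambda-K-1|<2\sqrt K\}$ and $F_1=\{|\lambda-K-1|<K+1\}$.

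\noindent 4). The set $F+\supp\nu$ is no restriction if $\supp\nu=\R$, nor in the two cases of the corollary below. On a tree that is not regular, a law whose support has large gaps may produce spectrum in $J$ outside $F+\supp\nu$. We do not determine the type of that spectrum.

\begin{cor}\label{cor}
\emph{(a)} Let $A$ be the adjacency operator of the Bethe lattice of degree $K+1\ge3$. For every $\delta>0$ there is $\epsilon>0$ such that, for every $\epsilon$-weak $\nu$, the operator $A+V$ almost surely has no singular spectrum in $[-K-1+\delta,K+1-\delta]$. In particular there is $\epsilon_K>0$ such that $A+V$ is almost surely purely absolutely continuous whenever $\supp\nu\subset[-\epsilon_K,\epsilon_K]$.

\emph{(b)} On $\T$, let $S$ be the finite set consisting of $D$ and the eigenvalues of $\Delta$. For every open set $\mathcal N\supset S$ there is $\epsilon>0$ such that, if $\supp\nu\subset[-\epsilon,\epsilon]$, then $H$ almost surely has no singular spectrum outside $\mathcal N$.
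\end{cor}

Theorem~\ref{main} follows from a bound on $G_x(\lambda)=\langle\delta_x,(H-\lambda)^{-1}\delta_x\rangle$. Put
$$\w(z)=\frac{1+|z|^2}{\im z},\qquad R(E,\eta)=\{\alpha+\ii\beta:\alpha\in E,\ 0<\beta\le\eta\}.$$
Since $V$ has no moments, we must first discard an event of small probability. This event will not depend on $\lambda$.

\begin{thm}\label{green}
For $J$, $\epsilon$ and $\nu$ as in Theorem~\ref{main}, every point of $J\cap(F+\supp\nu)$ is interior to a compact interval $E$ with the following property. There is $\eta>0$, and for each $x\in\T$ there are events $\Omega_n$ with $\PP(\Omega_n)\to1$, such that
$$\sup_{\lambda\in R(E,\eta)}\E\big(\w(G_x(\lambda))^p;\Omega_n\big)<\infty\qquad\text{for all } n \text{ and all } p\ge1.$$
\end{thm}

\noindent{\bf Proof of Theorem~\ref{main}.} By Fatou's lemma and Fubini's theorem,
$$\liminf_{\beta\searrow0}\int_E\w(G_x(\alpha+\ii\beta))^2\,d\alpha<\infty$$
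almost surely on each $\Omega_n$, and hence almost surely. By Proposition~\ref{crit}, the spectral measure of $\delta_x$ is absolutely continuous in the interior of $E$, with almost everywhere positive density. There are countably many $x$, and the interiors of countably many such intervals cover $J\cap(F+\supp\nu)$. \qed

\section{Outline of the Proof}\label{outline}

Let $H^y$ be the compression of $H$ to the subtree formed by $y$ and its descendants. The forward Green function $G^y(\lambda)=\langle\delta_y,(H^y-\lambda)^{-1}\delta_y\rangle$ lies in $\HH$, and the resolvent identity gives
\begin{equation}\label{schur}
-1/G^y=\lambda-\deg y-V(y)+\sum_{y'}G^{y'},
\end{equation}
where $y'$ runs over the forward neighbors of $y$.

The \emph{cell} of a principal vertex $x$ consists of $x$ and the auxiliary vertices on its forward edges. It has $M=1+\sum m_i$ vertices. Write $q\in\R^M$ for the potential on the cell, with $q_0=V(x)$ and with $q_{ij}$ the value at the $j$-th auxiliary vertex of edge $i$. Let $|q|$ be the maximum norm. Set
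$$T_i=\begin{pmatrix}0&-1\\1&\lambda-2-q_{i1}\end{pmatrix}\cdots\begin{pmatrix}0&-1\\1&\lambda-2-q_{im_i}\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad b=\lambda-K-1-q_0 .$$
Let $(c_i,d_i)$ be the bottom row of $T_i$ and let $f_i$ be its M\"obius map, so that $f_i'(z)=(c_iz+d_i)^{-2}$. For principal $x\ne o$, the variables $\zeta^x=-1/G^x$ are identically distributed and satisfy
\begin{equation}\label{rec}
\zeta^x=\phi(\zeta^{x_1},\dots,\zeta^{x_K},q,\lambda),\qquad \phi(z_1,\dots,z_K,q,\lambda)=b+\sum_{i=1}^Kf_i(z_i).
\end{equation}

For $V=0$ we write $\zeta^x=\zeta_\lambda$. We need the following facts from Section~\ref{free}, for $q=0$ and real $\lambda\notin D$. All $c_i$ are nonzero. The boundary value $\zeta_\lambda$ is the only $z\in\HH\cup\R$ with
\begin{equation}\label{fix}
\phi(z,\dots,z,0,\lambda)=z,\qquad\sum_i|c_iz+d_i|^{-2}\le1 .
\end{equation}
Moreover $a_i=|c_i\zeta_\lambda+d_i|^{-1}>0$, and $\zeta_\lambda\in\HH$ exactly when $\lambda\in F$.

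The weight $\w(G^x)=\w(\zeta^x)$ is the squared length of the column vector
$$v^x=(\zeta^x,1)^t/\sqrt{\im\zeta^x}.$$
Unlike a point of $\HH$, this vector can be rescaled. Let $v_0,v_1,\dots,v_K$ be the vectors attached to $x,x_1,\dots,x_K$. Then, for all $\alpha,\beta,\beta_i\in\C$,
\begin{equation}\label{star}
|(\alpha,\beta)v_0|^2\le\sum_{i=1}^K|(\alpha,\beta_i)T_iv_i|^2\qquad\text{whenever}\quad\sum_i\beta_i=\beta+\alpha b .
\end{equation}
To see this, put $t_i=f_i(\zeta^{x_i})$. Applying $\im(-1/(t+u))\ge\im t/|t+u|^2$, valid for $\im u\ge0$, to each factor of $T_i$ gives $\im t_i\ge\im\zeta^{x_i}/|c_i\zeta^{x_i}+d_i|^2$. So the $i$-th term on the right of \eqref{star} is at least $|\alpha t_i+\beta_i|^2/\im t_i$. Since $\alpha\zeta^x+\beta=\sum(\alpha t_i+\beta_i)$ and $\im\zeta^x\ge\sum\im t_i$, the Cauchy--Schwarz inequality gives \eqref{star}.

Inequality \eqref{star} is homogeneous in the vectors and is preserved under limits, so we take it as our definition. Write $v=(v',v'')^t$, $W=|v|^2$ and $\kappa=1/(4K+4)$.

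\begin{defn}
A \emph{solution} for $(\lambda,\nu)$, $\lambda\in\HH\cup\R$, consists of a random $q$ with law $\nu^{\otimes M}$ and random vectors $v_0,\dots,v_K\in\C^2$, all distributed as one vector $v$, such that $q,v_1,\dots,v_K$ are independent and \eqref{star} holds almost surely. It is \emph{normalized} if $\PP(W>1)\le\kappa\le\PP(W\ge1)$. It is \emph{real} if $\lambda\in\R$ and $\im(v'\overline{v''})=0$ almost surely.
\end{defn}

Fix $\lambda_0\in F_1$. Choose $\epsilon_0>0$ so that no $c_i$ vanishes for $|\lambda-\lambda_0|\le\epsilon_0$ and $|q|\le\epsilon_0$. The proof rests on two lemmas.

\begin{lem}\label{tail}
Suppose $|\lambda-\lambda_0|\le\epsilon_0$ and $\PP(|q|>\epsilon_0)\le1/(4K)$.
\begin{itemize}
\item[(i)] For each $Q\ge\epsilon_0$ there is $C_Q$, independent of $\lambda$ and $\nu$, such that every normalized solution satisfies
$$\PP(W>C_Q^{\,n})\le2^{-n}+2(K+2)\,\PP(|q|>Q)\qquad(n\ge0).$$
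If $\nu=\delta_0$, then $W$ has moments of all orders.
\item[(ii)] If such pairs $(\lambda_j,\nu_j)$ converge to $(\lambda,\nu)$, the laws weakly, then any normalized solutions for them have a subsequence converging in law to a normalized solution for $(\lambda,\nu)$.
\item[(iii)] There is $C\ge1$ with the following property. Let $\lambda\in\HH$, let $x\neq o$ be principal, and let $|V|\le\epsilon_0$ on the cells of $x$ and of its children. Then $\w(G^x)$ is at most $C$ times the second largest of the $K^2$ numbers $\w(G^y)$, $y$ a grandchild of $x$.
\end{itemize}
\end{lem}

\begin{lem}\label{noreal}
There is $\epsilon>0$ such that no real normalized solution exists when $|\lambda-\lambda_0|\le\epsilon$, $\nu$ is $\epsilon$-weak and $\lambda\in F+\supp\nu$.
\end{lem}

A real solution is a version of the linearized equation of Abou-Chacra, Anderson and Thouless~\cite{AAT}. The mechanism that excludes it is the resonant delocalization of~\cite{AW}, which we derive in a different way. In~\cite{AW} the density of $V$ is used to produce resonances. We show instead that the branching of the tree creates a density by itself. The use of a convex weight comes from~\cite{FHS,H}, and a related passage to a rescaled limit appears in~\cite{JLW}.

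To handle large values of $V$ we single out a class of vertices. Let $x\ne o$ be principal, and call the $N=K^4$ principal vertices four generations below $x$ its \emph{successors}. Call $x$ \emph{clean} if $|V|\le\epsilon_0$ on the cells of $x$ and of the next three generations of principal descendants. Every $x$ is \emph{$0$-robust}. We say that $x$ is \emph{$(n+1)$-robust} if it is clean and at most one successor fails to be $n$-robust. These conditions get stronger as $n$ grows, and $x$ is \emph{robust} if it satisfies all of them.

From now on $\epsilon$ is as in Lemma~\ref{noreal}, and so small that $\epsilon\le\epsilon_0/2$ and $NM\epsilon\le1/(4N^2)$. Then every $\epsilon$-weak law satisfies the hypothesis of Lemma~\ref{tail}, and a vertex fails to be clean with probability at most $1/(4N^2)$.

\begin{thm}\label{forward}
Let $\nu$ be $\epsilon$-weak and let $\lambda_1\in F+\supp\nu$ satisfy $|\lambda_1-\lambda_0|\le\epsilon$. There are a compact interval $E$ centered at $\lambda_1$ and $\eta>0$ such that, for all $p\ge1$ and all principal $x\ne o$,
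$$\sup_{\lambda\in R(E,\eta)}\E\big(\w(G^x(\lambda))^p;\ x\text{ is robust}\big)<\infty .$$
\end{thm}

\begin{proof}
For $\lambda\in\HH$ choose $t(\lambda)>0$ so that the vectors $v^x/\sqrt{t(\lambda)}$ form a normalized solution. These vectors satisfy $\im(v'\overline{v''})=1/t(\lambda)$. If $t(\lambda_j)\to\infty$ along some sequence $\lambda_j\to\lambda_1$, then Lemma~\ref{tail}(ii) yields a real normalized solution for $(\lambda_1,\nu)$, contrary to Lemma~\ref{noreal}. So $t$ is bounded on some strip $R(E,\eta)$ with $E$ centered at $\lambda_1$. We take this strip within distance $\epsilon_0$ of $\lambda_0$. By Lemma~\ref{tail}(i) there is $t_0$ with
$$\PP(\w(G^x(\lambda))>t_0)\le1/(2N^2)\qquad\text{for all }\lambda\in R(E,\eta).$$

If $x$ is clean and $\w(G^x)>C^2t$, two applications of Lemma~\ref{tail}(iii) show that at least four successors $y$ have $\w(G^y)>t$. If $x$ is $(n+1)$-robust, at least three of these are $n$-robust. The subtrees of distinct successors are independent. Hence the numbers
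$$p_n=\PP\big(x\text{ is $n$-robust},\ \w(G^x)>C^{2n}t_0\big)$$
satisfy $p_{n+1}\le N^2p_n^2$. Since $N^2p_0\le1/2$, we get $p_n\le2^{-2^n}$ uniformly in $\lambda$. This bounds every moment.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{green}.} Cover $J$ by finitely many intervals $|\lambda-\lambda_0|<\epsilon(\lambda_0)$, and let $\epsilon$ be the smallest of these radii. Now combine Theorem~\ref{forward} with Lemma~\ref{site}, which bounds $\w(G_x)$ by the weights at finitely many robust vertices. \qed

\section{Proofs of Lemma~\ref{tail} and Lemma~\ref{noreal}}

We first prove Lemma~\ref{tail}. We then identify the real solutions at zero disorder. For nonzero disorder we show that the ratio $v'/v''$ of a real solution dominates Lebesgue measure on the whole line, and that this is incompatible with $\sum a_i>1$.

\medskip
\noindent{\bf Proof of Lemma~\ref{tail}.} Put $X=|v''|^2$. There is $B=B(Q)\ge1$ such that
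\begin{align}
W_0&\le B\max_{i\ge1}W_i,\qquad X_0\le B\min_{i\ge1}W_i&&\text{if }|q|\le Q,\label{ab}\\
W_0&\le B\max(X_0,X_1,\dots,X_K)&&\text{if }|q|\le\epsilon_0.\label{c}
\end{align}
For the first bound in \eqref{ab}, use \eqref{star} with $(\alpha,\beta)=(1,0)$ and $(0,1)$, and with $\beta_2=\dots=\beta_K=0$. For the second, take $\alpha=0$, $\beta=\beta_i=1$ and the other $\beta_j$ zero. For \eqref{c}, take $\alpha=1$ and let $-\beta_ic_i$ be the upper left entry of $T_i$. Since $\det T_i=1$, we have $(1,\beta_i)T_i=(0,-1/c_i)$. Thus $|v_0'+\beta v_0''|^2\le\sum|c_i|^{-2}X_i$ with $\beta$ bounded, and \eqref{c} follows.

(i) Let $p(t)=\PP(W>t)$ and $e=\PP(|q|>Q)$. By \eqref{ab}, $\PP(X>Bt)\le e+p(t)^2$. Treating the cases $|q|\le\epsilon_0$, $\epsilon_0<|q|\le Q$ and $|q|>Q$ separately gives
$$p(B^2t)\le(K+1)\big(e+p(t)^2\big)+K\,\PP(|q|>\epsilon_0)\,p(t)+e .$$
For $t\ge1$ we have $p(t)\le\kappa$, so $p(B^2t)\le p(t)/2+(K+2)e$. Iterating proves the bound with $C_Q=B^2$. If $\nu=\delta_0$, then $p(B^2t)\le(K+1)p(t)^2$, and so $p(B^{2n})\le4^{-2^n}$.

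(ii) By (i), the joint laws of $(q,v_0,\dots,v_K)$ are tight. Independence, equality of the marginals, the closed condition \eqref{star} and both normalization inequalities pass to weak limits.

(iii) Write $x_{ij}$ for the children of $x_i$, and use the vectors $v^y$. By \eqref{ab},
$$X_{x_i}\le B\min_jW_{x_{ij}},\qquad X_x\le B^2\min_i\max_jW_{x_{ij}}.$$
Each of these minima is at most the second largest of the $W_{x_{ij}}$. Now apply \eqref{c}. \qed

\medskip
Consider a real solution. When $v\ne0$ put $\zeta=v'/v''\in\Rh=\R\cup\{\infty\}$. Suppose that $v_j\ne0$ and $f_j(\zeta_j)\ne\infty$ for all $j\ne i$. Taking $\beta_j=-\alpha f_j(\zeta_j)$ for $j\neq i$ in \eqref{star} gives $|(\alpha,\beta)v_0|\le|(\alpha,\beta)g_iv_i|$ for all $\alpha,\beta$, where $g_i$ is the real matrix below. Therefore
\begin{equation}\label{path}
v_0=c\,g_iv_i\quad\text{with }|c|\le1,\qquad g_i=\begin{pmatrix}1&b+\sum_{j\ne i}f_j(\zeta_j)\\0&1\end{pmatrix}T_i .
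\end{equation}
We also write $g_i$ for the M\"obius map of this matrix. If instead some $f_j(\zeta_j)$ is infinite, then \eqref{star} with $\alpha=0$ and $\beta=\beta_j=1$ gives $v_0''=0$. So when no vector vanishes, $\zeta_0=\phi(\zeta_1,\dots,\zeta_K,q,\lambda)$, where a sum with an infinite term is $\infty$.

The next proof uses a variance argument of the kind found in~\cite{DS,JL}.

\begin{prop}\label{zero}
Let $\lambda\in F_1$ and suppose that there is a real normalized solution for $(\lambda,\delta_0)$. Then $\lambda\notin F$, and almost surely $v\ne0$ and $\zeta=\zeta_\lambda$.
\end{prop}

\begin{proof}
Let $z=\zeta_\lambda$ and $\gamma=|v'-zv''|^2$. By Lemma~\ref{tail}(i), applied with $\lambda_0=\lambda$, we have $\E\gamma^2<\infty$. Take $\alpha=1$, $\beta=-z$ and $\beta_i=-f_i(z)$ in \eqref{star}. Since $(1,-f_i(z))T_i=(c_iz+d_i)^{-1}(1,-z)$, we obtain
\begin{equation}\label{gam}
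\gamma_0\le\sum_ia_i^2\gamma_i .
\end{equation}
By \eqref{fix}, $\sum a_i^2\le1$, and so $\sum a_i^4<1$. Squaring \eqref{gam} and taking expectations gives $\Var\gamma\le(\sum a_i^4)\Var\gamma$. Hence $\gamma$ is constant.

Suppose $\gamma>0$. Then $v\neq0$, and equality holds in \eqref{gam}. So our $\beta_i$ minimize the right side of \eqref{star} among all choices with the same sum. Write $T_iv_i=(s_i,y_i)^t$. The condition for a minimum is that $\overline{y_i}(s_i+\beta_iy_i)$ does not depend on $i$. These variables are independent, so they all equal a constant $c$. Also $|s_i+\beta_iy_i|^2=a_i^2\gamma$ is a positive constant.

If $c=0$, then $y_i=0$ almost surely. This forces $v_0''=0$, hence $v_i''=0$, and then $y_i=c_iv_i'\ne0$, a contradiction. If $c\ne0$, then $|y_i|$ and $s_i/y_i$ are constant. So $\zeta$ equals a constant $t$ with all $f_i(t)$ finite. By \eqref{path}, $t=\phi(t,\dots,t,0,\lambda)\in\R$, and $|v''|=|y_i|/|c_it+d_i|$ is constant. Minimizing \eqref{star} over the $\beta_i$, with $\alpha=0$ and $\beta=1$, gives $|v_0''|^{-2}\ge\sum|y_i|^{-2}$. This says that $t$ satisfies \eqref{fix}. Hence $t=z$ and $\gamma=0$, again a contradiction.

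Thus $\gamma=0$, and $v$ is a multiple of $(z,1)^t$. The solution is real and $\PP(v\ne0)\geq\kappa$, so $z$ is real. If some $v_i$ vanishes, taking $\beta_j=-\alpha f_j(z)$ for $j\ne i$ shows that $v_0=0$. So $\PP(v\ne0)\le\PP(v\ne0)^K$, which gives $\PP(v\ne0)=1$.
\end{proof}

\subsection*{Reduction to solutions concentrated near $\zeta_{\lambda_0}$}

If $\lambda_0\in F$, Lemma~\ref{noreal} already follows from Lemma~\ref{tail}(ii) and Proposition~\ref{zero}. So assume that $z=\zeta_{\lambda_0}$ is real. Write $a_i=a_i(\lambda_0)\in(0,1)$.

Let $\phi_2$ be the recursion iterated twice. It is a function of $K^2$ variables and of the potential on $K+1$ cells. At $(z,\dots,z)$, with zero potential and $\lambda=\lambda_0$, its value is $z$ and its partial derivatives are the $K^2\geq4$ positive numbers $a_i^2a_j^2$. Their sum is at most $1$, so any two of them have sum less than $1$.

Choose $u_i\in(0,a_i)$ and a small $\sigma>0$ with
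\begin{equation}\label{gain}
(1-\sigma)\sum_iu_i>1+\sigma .
\end{equation}
This is where $\lambda_0\in F_1$ is used. Next choose a small $r>0$ and then a smaller $\delta>0$, and put
$$I=[z-2r,z+2r],\qquad I'=[z-r,z+r],\qquad I_0=(z-\delta,z+\delta).$$
By continuity we can arrange the following whenever $\lambda$ is real, $|\lambda-\lambda_0|\le\delta$, and the potentials involved are bounded by $\delta$.
\begin{itemize}
\item[(A)] If $\zeta_j\in I_0$ for all $j\ne i$, then $u_i^2\le g_i'\le1-\sigma$ on $I$ and $|g_i(z)-z|\le\sigma r$. In particular $g_i(I)\subset I$ and $g_i(I')\subset I'$.
\item[(B)] On $I^{K^2}$ the first derivatives of $\phi_2$ are bounded below by a positive constant, any two of them have sum at most $1-\sigma$, and the second derivatives are uniformly bounded. If all but two variables are fixed in $I_0$, then $\phi_2$ maps $I\times I$ into $I$.
\end{itemize}
We also require $(1-\delta)^M(1-2\delta)^{K-1}\ge1-\sigma$ and $((K+1)M+K^2)\delta\le K^{-4}/2$. None of these choices depends on $\nu$.

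By Lemma~\ref{tail}(ii) and Proposition~\ref{zero}, there is $\epsilon\le\delta$ such that every real normalized solution with $|\lambda-\lambda_0|\le\epsilon$ and $\epsilon$-weak $\nu$ satisfies
\begin{equation}\label{conc}
\PP(v\ne0,\ \zeta\in I_0)\ge1-\delta .
\end{equation}
\emph{For the rest of this section we assume that such a solution exists with $\lambda\in F+\supp\nu$.} Then $\nu$ is not a point mass $\delta_a$, since otherwise we would have a real normalized solution for $(\lambda-a,\delta_0)$ with $\lambda-a\in F$.

Let $\mathcal A_i$ be the event that $|q|\le\delta$ and that $v_j\ne0$, $\zeta_j\in I_0$ for all $j\ne i$. The pair $(\mathcal A_i,g_i)$ is independent of $v_i$, and $\PP(\mathcal A_i)\ge1-\sigma$. The events $\mathcal A_i\cap\{v_i=0\}$ are disjoint, and each implies $v_0=0$ by \eqref{path}. So $\PP(v=0)\ge K(1-\sigma)\PP(v=0)$. By \eqref{gain}, $K(1-\sigma)>1$, and hence $v\ne0$ almost surely. Let $\mu$ be the law of $\zeta$.

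\subsection*{Branching creates a density}

For linear recursions it is known that branching makes the fixed point absolutely continuous; see~\cite{L}. We need a nonlinear version.

\begin{lem}\label{smooth}
Let $\Psi:I\times I\to I$ be a random $C^2$ map. Assume that $0<c\le\partial_1\Psi,\partial_2\Psi\le\theta<1$ and that the second derivatives are bounded by $C$, where $c,\theta,C$ are deterministic. Let $Z$ be a nonconstant $I$-valued random variable with the same law as $\Psi(Z_1,Z_2)$, where $\Psi,Z_1,Z_2$ are independent and $Z_1,Z_2$ are copies of $Z$. Then $Z$ has a density.
\end{lem}

\begin{proof}
After an affine change of variable, $I$ has length one.

\emph{Step 1.} Let $h_1,h_2,\dots$ be independent copies of $\Psi(\cdot,Z_2)$, and put $k_n=h_1\circ\dots\circ h_n$. We have $|(\log h_j')'|\le C/c$, and each $h_j$ contracts by $\theta$. So $\sup k_n'\le L\inf k_n'$ with $L=\exp(C/(c(1-\theta)))$. Given $0<s\le1$, stop at the first $n\geq0$ with $\sup k_n'\le s$. This is a bounded stopping time. We obtain a random map $k$ and an independent copy $Z'$ of $Z$ with
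\begin{equation}\label{stop}
Z\overset{d}{=}k(Z'),\qquad cs/L\le k'\le s,\qquad\sup k'\le L\inf k' .
\end{equation}

\emph{Step 2.} There is $c_1>0$ such that $|\E e^{\ii u(Z)}|\le1-c_1$ for every real $u\in C^1(I)$ with $\inf|u'|\ge1$ and $\sup|u'|\le L\inf|u'|$. Indeed, use \eqref{stop} with $s=1/\sup|u'|$. Then $c/L^2\le|(u\circ k)'|\le1$. Let $Z''$ be a further independent copy of $Z$. Since $\cos t\le1-t^2/3$ for $|t|\le1$,
$$\big|\E(e^{\ii u(k(Z'))}\mid k)\big|^2=\E\big(\cos(u(k(Z'))-u(k(Z'')))\mid k\big)\le1-\tfrac23c^2L^{-4}\Var Z .$$

\emph{Step 3.} Iterating the equation $n$ times gives $Z\overset d=\Psi_n(Z_1,\dots,Z_{2^n})$, with all the ingredients independent. By the chain rule, the first derivatives of $\Psi_n$ lie in $[c^n,1]$, and the absolute values of its second derivatives sum to at most $C_1^n$ for some constant $C_1$.

Let $|\xi|$ be large. Choose $n$ with $\log^2|\xi|\le2^n<2\log^2|\xi|$, and represent each $Z_j$ independently as $k_j(Z_j')$ with $s=|\xi|^{-9/10}$. Condition on $\Psi_n$ and on all the $k_j$. Each $Z_j$ then ranges over an interval of length at most $s$, so Taylor's formula gives
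$$\xi\Psi_n=\text{const}+\sum_j\xi b_jk_j(Z_j')+O(C_1^n|\xi|s^2),\qquad c^n\le b_j\le1 .$$
Both $c^{-n}$ and $C_1^n$ are bounded by powers of $\log|\xi|$. Therefore Step~2 applies to each function $\xi b_jk_j$, and the $Z_j'$ are independent. We conclude that
$$|\E e^{\ii\xi Z}|\le(1-c_1)^{2^n}+O(C_1^n|\xi|^{-4/5})=O(|\xi|^{-3/4}).$$
So the characteristic function of $Z$ is square integrable, and $Z$ has a density.
\end{proof}

The law $\mu$ need not be supported in $I$, so we apply the lemma to a part of it.

\begin{prop}\label{acpart}
The restriction of $\mu$ to $I$ has a nonzero absolutely continuous component.
\end{prop}

\begin{proof}
We first show that $\mu|_{I_0}$ is not concentrated at one point $t$. Suppose it is. By \eqref{conc}, with positive probability $|q|\le\delta$ and $\zeta_0=\dots=\zeta_K=t$. Fix such a $q\in(\supp\nu)^M$, and let $g=\phi(\cdot,t,\dots,t,q,\lambda)$. This M\"obius map sends $\supp\mu$ into itself and, by (A), has $t$ as an attracting fixed point. Since $t$ is isolated in $\supp\mu$, the only other point that $\supp\mu$ can contain is the repelling fixed point of $g$. Replacing $q_0$ by another point of $\supp\nu$ shows that $g+d$ also sends $\supp\mu$ into itself, for some $d\ne0$. Hence $t+d\in\supp\mu$, so $g(t+d)=t+d$, and then $t+2d\in\supp\mu$. This is a third point, a contradiction.

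Put $\vartheta=K^{-4}$. Let $\mathcal C$ be the set of probability measures $\pi$ on $I$ with $(1-\vartheta)\pi\le\mu$. It is nonempty by \eqref{conc}. Viewed as a set of densities, it is convex and weakly compact in $L^2(\mu)$.

Given $\pi\in\mathcal C$, write $\mu=(1-\vartheta)\pi+\vartheta\pi^*$. Draw the $K^2$ arguments of $\phi_2$ independently. With probability $1-\vartheta$ an argument is \emph{marked} and drawn from $\pi$; otherwise it is drawn from $\pi^*$. Draw the potential independently from $\nu$. The resulting value of $\phi_2$ has law $\mu$. Let $\mathcal E$ be the event that the potential is bounded by $\delta$, at least two arguments are marked, and all arguments other than the first two marked ones lie in $I_0$. Then
$$\PP(\mathcal E^c)\le(K+1)M\delta+\tbinom{K^2}{2}\vartheta^2+K^2\delta\le\vartheta .$$
Let $\widetilde\pi$ be the law of $\phi_2$ conditioned on $\mathcal E$. It is supported in $I$ by (B), and $(1-\vartheta)\widetilde\pi\le\PP(\mathcal E)\widetilde\pi\le\mu$. So $\widetilde\pi\in\mathcal C$.

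The measure $\PP(\mathcal E)\widetilde\pi$ is a finite sum of images of product measures. Their factors have uniformly bounded densities and depend weakly continuously on $\pi$. Hence $\pi\mapsto\widetilde\pi$ is weakly continuous, and by the Schauder--Tychonoff theorem it has a fixed point $\pi$.

Conditionally on $\mathcal E$, the first two marked arguments are independent with law $\pi$. They are also independent of the map $\Psi$ obtained by freezing everything else in $\phi_2$. By (B), this $\Psi$ satisfies the hypotheses of Lemma~\ref{smooth}. On the part of $\mathcal E$ where arguments $1$ and $2$ are marked, argument $3$ is independent of the rest and has law $\mu(\cdot\mid I_0)$, which is not a point mass. Since $\phi_2$ is strictly increasing in that argument, $\pi$ is not a point mass. So $\pi$ has a density, and $\mu\ge(1-\vartheta)\pi$.
\end{proof}

\begin{prop}\label{full}
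There is $C<\infty$ such that, as measures on $\R$,
\begin{equation}\label{minor}
\PP(\zeta\in dt,\ W\le C)\ge\frac{dt}{C(1+t^2)} .
\end{equation}
\end{prop}

\begin{proof}
Let $U\subset\Rh$ be the union of the open arcs on which \eqref{minor} holds for some $C$. By compactness it suffices to show that $U=\Rh$.

\emph{The set $U$ is not empty.} By Proposition~\ref{acpart}, for large $C$ the measure $\PP(\zeta\in dt,W\le C)$ dominates $h(t)\,dt$, where $h\geq0$ is bounded, nonzero and supported in $I$. Restrict to the event that $|q|\le\delta$, that $\zeta_j\in I_0$ for $j\ge3$, and that $\zeta_j\in I$ and $W_j\le C$ for $j=1,2$. On this event $W_0$ is bounded, by \eqref{path}. Given $q$ and $\zeta_3,\dots,\zeta_K$, the law of $\zeta_0$ on this event dominates a translate of the convolution of the images of $h\,dt$ under $f_1$ and $f_2$. These convolutions have continuous and uniformly bounded densities. Their mixture therefore has a continuous nonzero density, which is bounded below on some interval.

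\emph{The set $U$ is invariant.} Let $t_1,\dots,t_K\in U$ and $q\in(\supp\nu)^M$, and suppose that $f_j(t_j)$ is finite for $j\ne i$. We claim that $\phi(t_1,\dots,t_K,q,\lambda)\in U$. With positive probability the matrix $g_i$ is as close as we like to its value at these data, and $g_i$ is independent of $v_i$. By \eqref{path}, $\zeta_0=g_i(\zeta_i)$ and $W_0\le\|g_i\|^2W_i$. So the lower bound near $t_i$ is carried to a lower bound near the image point, as claimed.

Now choose $a\in\supp\nu$ with $\lambda-a\in F$, and take $q=(a,\dots,a)$. Then
$$f_i(t)=e_i-\frac{h_i}{t-p_i},\qquad h_i>0,\quad e_i,p_i\in\R,$$
and $\Phi(t)=\phi(t,\dots,t,q,\lambda)$ has the fixed point $\zeta_{\lambda-a}\in\HH$. By the claim, $\Phi(U)\subset U$. (At a pole shared by several $f_i$, move all arguments but one slightly within $U$.) A M\"obius map conjugates $\Phi$ to a finite Blaschke product fixing $0$, whose degree is the number of distinct $p_i$.

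If the degree is at least two, the derivative of the Blaschke product has modulus greater than $1$ on the unit circle. Some iterate then maps any given arc onto the circle, so $U=\Rh$.

Otherwise all $p_i$ equal some $p$, and $\Phi$ is conjugate to a nontrivial rotation. If the rotation is irrational, then $U=\Rh$. If it is rational, then $\Phi^{-1}(U)=U$. The claim now shows that the open set $\{1/(t-p):t\in U,\ t\ne p\}\subset\R$ is closed under averages with weights proportional to $h_i$. It is therefore an interval. So $U$ is either $\Rh$ or a proper arc, and no proper arc is invariant under a nontrivial rotation.
\end{proof}

\noindent{\bf Proof of Lemma~\ref{noreal}.} We derive a contradiction. For finite $\zeta$ put $Y=|v''|^{-2}=(1+\zeta^2)/W$, and define a measure on $\R$ by
$$m(B)=\E\big(Y^{1/2};\ \zeta\in B\big).$$
By \eqref{path}, on $\mathcal A_i$ we have $\zeta_0=g_i(\zeta_i)$, and $Y_0\ge g_i'(\zeta_i)Y_i$ when $\zeta_0$ and $\zeta_i$ are finite. We use \eqref{gain} twice.

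\emph{Step 1: $m(I)<\infty$.} Let $\tau(y)=\PP(\zeta\in I,Y>y)$. Choose $y_0>0$ with $\PP(\zeta\in I_0,Y\le y_0)\ge1-2\delta$. For $y\ge y_0$ consider the events
$$\mathcal A_i\cap\{Y_j\le y\text{ for }j\ne i\}\cap\{\zeta_i\in I,\ Y_i>y/u_i^2\},\qquad i=1,\dots,K.$$
They are disjoint, and by (A) each implies $\zeta_0\in I$ and $Y_0>y$. Hence
$$\tau(y)\ge(1-\sigma)\sum_i\tau(y/u_i^2).$$
Multiply by $y^{-1/2}$ and integrate from $y_0$ to $s$. With $\Lambda(s)=\int_{y_0}^sy^{-1/2}\tau(y)\,dy$, we get
$$\Lambda(s)\ge(1-\sigma)\sum_iu_i\big(\Lambda(s)-\Lambda(y_0/u_i^2)\big).$$
By \eqref{gain}, $\Lambda$ is bounded. Thus $m(I)<\infty$.

\emph{Step 2.} Let $\ell$ be the supremum of the constants $c\geq0$ such that
$$m(dt)\ge c\,\frac{dt}{|t-z|}\qquad\text{on }\R\setminus I' .$$
Step~1 gives $\ell<\infty$, because $I\setminus I'$ has positive length. Proposition~\ref{full} gives $m(dt)\ge C^{-3/2}(1+t^2)^{-1/2}dt$, so $\ell>0$.

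Let $B\subset\R\setminus I'$ be a Borel set. On $\mathcal A_i$ the set $g_i^{-1}(B)$ misses $I'\supset I_0$, by (A). So the events $\mathcal A_i\cap\{\zeta_i\in g_i^{-1}(B)\}$ are disjoint, and
$$m(B)\ge\sum_i\E\Big(\int_{\R\cap g_i^{-1}(B)}g_i'(t)^{1/2}\,m(dt);\ \mathcal A_i\Big)\ge\ell\sum_i\E\Big(\int_{g_i^{-1}(B)}\frac{g_i'(t)^{1/2}}{|t-z|}\,dt;\ \mathcal A_i\Big).$$
Every M\"obius map satisfies $(g(t)-g(z))^2=g'(t)g'(z)(t-z)^2$. After the substitution $s=g_i(t)$, the last inner integral therefore equals
$$g_i'(z)^{1/2}\int_B\frac{ds}{|s-g_i(z)|}\ \ge\ \frac{u_i}{1+\sigma}\int_B\frac{ds}{|s-z|},$$
where we used (A) and $|s-z|\ge r$. Since $B$ is arbitrary,
$$\ell\ge\ell\,\frac{1-\sigma}{1+\sigma}\sum_iu_i .$$
As $0<\ell<\infty$, this contradicts \eqref{gain}. \qed

\section{Additional Results}

This section supplies the two auxiliary statements used above, proves Corollary~\ref{cor}, and shows that $F_1$ is optimal.

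\subsection{A Criterion for Absolute Continuity}

The following criterion is standard; compare~\cite{S,K,H}.

\begin{prop}\label{crit}
Let $G$ be the Stieltjes transform of a probability measure $\varrho$, and let $E$ be a compact interval. If $\liminf_{\beta\searrow0}\int_E\w(G(\alpha+\ii\beta))^2d\alpha<\infty$, then $\varrho$ is absolutely continuous in the interior of $E$, with almost everywhere positive density.
\end{prop}

\begin{proof}
We have $\w(G)\ge\im G$ and $\w(G)\ge1/\im G$. The measures $\pi^{-1}\im G(\alpha+\ii\beta)\,d\alpha$ converge weakly to $\varrho$, and along a sequence their densities are bounded in $L^2(E)$. So $\varrho$ has an $L^2$ density in the interior of $E$. This density is $\pi^{-1}\im G(\alpha+\ii0)$, and its reciprocal is square integrable by Fatou's lemma.
\end{proof}

\subsection{Passing from Robust Vertices to All Vertices}

\begin{lem}\label{site}
Let $\nu$ be $\epsilon$-weak, with $\epsilon$ as in Section~\ref{outline}, and let $x\in\T$. There are events $\Omega_n$ with $\PP(\Omega_n)\to1$, and constants $C_n$, such that on $\Omega_n$
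$$\w(G_x(\lambda))\le C_n\sum_{y\text{ robust},\ \dist(o,y)\le n}\w(G^y(\lambda))\qquad\text{for all }\lambda\in\HH,\ |\lambda-\lambda_0|\le\epsilon_0 .$$
\end{lem}

\begin{proof}
Let $p\le1/(4N^2)$ be the probability that a vertex is not clean, and let $r_n$ be the probability that it is not $n$-robust. Then $r_0=0$ and $r_{n+1}\le p+N^2r_n^2/2$. By induction $r_n\le2p$, so a vertex fails to be robust with probability at most $2p$.

Let $y_0,\dots,y_n$ be a chain in which each vertex is a successor of the previous one, and suppose that none is robust. Then for each $j<n$, either $y_j$ is not clean or it has a non-robust successor other than $y_{j+1}$. These $n$ events involve disjoint sets of sites, and each has probability at most $(2N+1)p$. There are $N^n$ chains starting at $y_0$, and $N(2N+1)p\le3/4$. So almost surely there is no infinite chain of non-robust vertices.

Start from a generation of principal vertices beyond $x$, and follow all chains until they meet a robust vertex. By K\"onig's lemma this produces a finite subtree $\T_0$, containing $o$ and $x$, all of whose outer neighbors are robust. Let $\Omega_n$ be the event that these neighbors lie within distance $n$ of $o$ and that $|V|\le n$ on $\T_0$. Then $\PP(\Omega_n)\to1$.

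Now regard $x$ as the root. This does not change $G^y$ at the outer neighbors $y$ of $\T_0$, and \eqref{schur} holds for the new orientation. Every vertex has between $1$ and $K+1$ forward neighbors. We have $\w(-1/t)=\w(t)$, and for $\im u\ge0$ and $1\le l\le K+1$,
$$\w(u+t_1+\dots+t_l)\le(K+2)(1+|u|^2)\sum_j\w(t_j).$$
Applying \eqref{schur} at the vertices of $\T_0$, from the outside in, proves the bound.
\end{proof}

\subsection{Proof of Corollary~\ref{cor}}

(a) The tree is bipartite, so $A+V$ is unitarily equivalent to $\Delta+V-K-1$. Theorem~\ref{main} covers the points $\lambda$ of the interval with $\dist(\lambda,\supp\nu)<2\sqrt K=\|A\|$. If this distance exceeds $\|A\|$, then $\lambda$ is in the resolvent set. The points where it equals $\|A\|$ form a countable set, so it remains to show that they are not eigenvalues. An eigenvector $\psi$ would satisfy
$$\|A\psi\|=\|(V-\lambda)\psi\|\ge\|A\|\,\|\psi\| .$$
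Then $2\sqrt K$ or $-2\sqrt K$ would be an eigenvalue of $A$, which is false. The last assertion follows because $2\sqrt K<K+1$.

(b) The set $\sigma(\Delta)\setminus F$ is finite by Lemma~\ref{freelem}, and $F$ contains no eigenvalue by Theorem~\ref{main} with $\nu=\delta_0$. So $S$ is finite and $\sigma(\Delta)\subset\overline F\cup S$.

Let $[c-r,c+r]$ be the convex hull of $\supp\nu$. For small $\epsilon$ each component of $F$ is longer than $2r$, so $F+\supp\nu=F+[c-r,c+r]$. Since $\overline F\setminus D\subset F_1$, the part of this set outside $\mathcal N$ lies in one compact subset of $F_1$ for all small $\epsilon$. Theorem~\ref{main} applies there.

Every other $\lambda\notin\mathcal N$ satisfies $\dist(\lambda-c,\sigma(\Delta))\ge r$. If the inequality is strict, then $\lambda\notin\sigma(H)$. Equality holds for finitely many $\lambda$. An eigenvector at such a point satisfies $\|(\Delta+c-\lambda)\psi\|\le r\|\psi\|$, so one of $\lambda-c\pm r$ is an eigenvalue of $\Delta$. For small $\epsilon$ this contradicts $\lambda\notin\mathcal N$. \qed

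\subsection{Optimality of the Energy Range}

On the Bethe lattice the next statement is due to Aizenman~\cite{A}, and we use his argument.

\begin{prop}\label{sharp}
Let $V=kq$ with the $q(x)$ independent standard Gaussians. All but finitely many points of $\R\setminus F_1$ have a neighborhood in which, for all small $k\ne0$, the spectrum of $H$ is almost surely pure point.
\end{prop}

\begin{proof}
By Lemma~\ref{freelem}(iii) there are an interval $E$ around the point, $\eta>0$ and $s\in(0,1)$ such that the symmetric kernel $|G_0(x,y;\lambda)|^s$ has uniformly bounded row sums for $\lambda\in R(E,\eta)$. Let $G$ be the kernel of $(H-\lambda)^{-1}$. Fix $x_0$ and put $u(x)=\E|G(x,x_0)|^s$.

As a function of $q(y)$, the entry $G(y,x_0)$ has the form $\alpha/(q(y)-\beta)$. For a Gaussian $q$, both $\E|q|^s|q-\beta|^{-s}$ and $\E|q-\beta|^{-s}$ are comparable to $(1+|\beta|)^{-s}$, uniformly in $\beta\in\C$. The identity $G=G_0-G_0VG$ therefore gives
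$$u(x)\le|G_0(x,x_0)|^s+C|k|^s\sum_y|G_0(x,y)|^su(y).$$
Since $u$ is bounded, iteration shows for small $|k|$ that $\sum_xu(x)$ is bounded uniformly on $R(E,\eta)$. Hence, for each $\alpha\in E$, almost surely
$$\lim_{\beta\searrow0}\sum_x|G(x,x_0;\alpha+\ii\beta)|^2<\infty .$$
The Simon--Wolff theorem~\cite{SW} states that this condition, for independent site potentials with absolutely continuous laws, makes the spectral measure of $\delta_{x_0}$ almost surely pure point in $E$.
\end{proof}

\section{On the free recursion relation}\label{free}

In this section $V=0$. Define polynomials by $P_{-1}=0$, $P_0=1$ and $P_{j+1}=(\lambda-2)P_j-P_{j-1}$. Then $(c_i,d_i)=(P_{m_i},-P_{m_i-1})$, and $D$ is the set of zeros of $c_1\cdots c_K$.

For $\lambda\in\HH$, the ratio $G_0(o,x_i)/G_0(o,x)$ is the product of the forward Green functions along edge $i$, including the one at $x_i$. By the chain rule its square is $f_i'(\zeta_\lambda)$. Thus
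$$a_i=|c_i\zeta_\lambda+d_i|^{-1},\qquad G_0(o,o)=-1/(\zeta_\lambda+1).$$
Removing $D$ in the definition of $F$ loses nothing. Indeed, at $\lambda\in D$ some $f_i$ is a real translation, so $z\mapsto\phi(z,\dots,z,0,\lambda)$ strictly increases $\im z$ and has no fixed point in $\HH$.

\begin{lem}\label{freelem}
\begin{itemize}
\item[(i)] The function $\zeta_\lambda$ extends continuously to $\R\setminus D$, where it is the only solution of \eqref{fix} in $\HH\cup\R$.
\item[(ii)] The set $F$ is a finite union of open intervals, and $\overline F\setminus D\subset F_1$.
\item[(iii)] The following hold for all real $\lambda_1$ outside a finite set. If $\lambda_1\notin F$, then $\lambda_1\notin\sigma(\Delta)$. If $\lambda_1\notin F_1$, there is $s\in(0,1)$ such that $\sup_x\sum_y|G_0(x,y;\lambda)|^s$ is bounded for $\lambda\in\HH$ near $\lambda_1$.
\end{itemize}
\end{lem}

\begin{proof}
(i) For $\lambda\in\HH$, imaginary parts in \eqref{rec} give $\sum a_i^2\le1$. As $\lambda$ tends to a point of $\R\setminus D$, this keeps $\zeta_\lambda$ away from the poles of the $f_i$, which are finite. So $\zeta_\lambda=b+\sum f_i(\zeta_\lambda)$ stays bounded, and each limit point solves \eqref{fix}. If $z\ne\tilde z$ are two solutions, subtracting their equations gives
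$$1=\sum_i\frac1{(c_iz+d_i)(c_i\tilde z+d_i)} .$$
This is a case of equality in the Cauchy--Schwarz inequality, so $\tilde z=\overline z$. That is impossible for distinct points of $\HH\cup\R$. Uniqueness follows, and with it continuity.

(ii) By (i), the graph of $\zeta_\lambda$ over $\R\setminus D$ is semialgebraic. So the open set $F$ is a finite union of intervals. On $F$, imaginary parts in \eqref{fix} give $\sum a_i^2=1$, and this extends to $\overline F\setminus D$. All $a_i$ are positive and $K\ge2$, so $\sum a_i>1$ there.

(iii) There are finitely many distinct functions $G^y$, and each extends continuously to $\R\setminus D$ with values in the Riemann sphere. Consider the points of $\R\setminus(D\cup F)$ at which $\sum a_i^2=1$, or $\sum a_i=1$, or some $G^y$ is $0$ or $\infty$. This set is semialgebraic, so it is finite unless it contains an interval. Put $\alpha_i=(c_i\zeta_\lambda+d_i)^{-1}$, which is real on this set. On a subinterval, one of the functions
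$$1-\sum\alpha_i^2,\qquad1-\sum\pm\alpha_i,\qquad G^y,\qquad1/G^y$$
would have zero boundary values, and so would vanish identically on $\HH$. This is false, since $G^y\in\HH$ and $\alpha_i\to0$ as $\lambda\to\ii\infty$.

Let $\lambda_1\notin F$ avoid $D$ and this finite set, and let $\lambda\in\HH\cup\R$ be close to $\lambda_1$. Let $\Gamma$ be multiplication by $G^y$. Define $(L\varphi)(y)=G^y\varphi(y^-)$, where $y^-$ is the neighbor of $y$ towards $o$, and $(L\varphi)(o)=0$. By \eqref{schur},
$$\Delta-\lambda=(1-L^t)\,\Gamma^{-1}(1-L).$$
Each row of $L^n$ has at most one nonzero entry, a product of forward Green functions along a path. A complete edge $i$ contributes a factor of modulus $a_i$. So if $\sum a_i(\lambda_1)^s<1$, the row and column sums of $|L^n(x,y)|^s$ decay exponentially in $n$, uniformly near $\lambda_1$.

We have $\sum a_i(\lambda_1)^2<1$. Taking $s=2$ shows that $1-L$ is invertible on $\ell^2(\T)$, so $\lambda_1\notin\sigma(\Delta)$. If $\lambda_1\notin F_1$, then $\sum a_i(\lambda_1)<1$ and we may take $s<1$. The asserted bound then follows from $G_0=(1-L)^{-1}\Gamma(1-L^t)^{-1}$ and $|\sum t_j|^s\le\sum|t_j|^s$.
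\end{proof}

\begin{thebibliography}{99}

\bibitem{AAT} R. Abou-Chacra, P. W. Anderson and D. J. Thouless, \emph{A selfconsistent theory of localization}, J. Phys. C 6 (1973), 1734--1752.

\bibitem{A} M. Aizenman, \emph{Localization at weak disorder: some elementary bounds}, Rev. Math. Phys. 6 (1994), 1163--1182.

\bibitem{ASW} M. Aizenman, R. Sims and S. Warzel, \emph{Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs}, Probab. Theory Related Fields 136 (2006), 363--394.

\bibitem{AW} M. Aizenman and S. Warzel, \emph{Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. 15 (2013), 1167--1222.

\bibitem{AB} A. Arras and C. Bordenave, \emph{Existence of absolutely continuous spectrum for Galton--Watson random trees}, arXiv:2105.10177.

\bibitem{DS} R. Drogin and C. K. Smart, \emph{The regular tree Anderson model at low disorder}, arXiv:2511.10564.

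\bibitem{FHS} R. Froese, D. Hasler and W. Spitzer, \emph{Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem}, Comm. Math. Phys. 269 (2007), 239--257.

\bibitem{H} F. Halasan, \emph{Absolutely continuous spectrum for the Anderson model on some tree-like graphs}, arXiv:0810.2516.

\bibitem{JL} V. Jak\v si\'c and Y. Last, \emph{Extended states on the Bethe lattice revisited}, arXiv:2610.11611.

\bibitem{JLW} V. Jak\v si\'c, Y. Last and S. Warzel, \emph{A note on extended states on the Bethe lattice}, arXiv:2609.06987.

\bibitem{KLW} M. Keller, D. Lenz and S. Warzel, \emph{Absolutely continuous spectrum for random operators on trees of finite cone type}, J. Anal. Math. 118 (2012), 363--396.

\bibitem{K} A. Klein, \emph{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. 133 (1998), 163--184.

\bibitem{L} Q. Liu, \emph{Asymptotic properties and absolute continuity of laws stable by random weighted mean}, Stochastic Process. Appl. 95 (2001), 83--107.

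\bibitem{O} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint (2026), github.com/openai/math.

\bibitem{S} B. Simon, \emph{$L^p$ norms of the Borel transform and the decomposition of measures}, Proc. Amer. Math. Soc. 123 (1995), 3749--3755.

\bibitem{SW} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.

\end{thebibliography}

\end{document}
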